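\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\usepackage[ruled]{algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\NP}{\mathtt{NP}}
\newcommand{\RP}{\mathtt{RP}}
\newcommand{\MIS}{\texttt{MIS}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A Dichotomy for Bilu-Linial Stability:\\ Independent Set and Boolean Constraint Satisfaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An instance of a weighted optimization problem is \emph{$\gamma$-stable} if its optimum stays the unique optimum when the weights are multiplied by arbitrary factors in $[1,\gamma]$. Bilu and Linial asked whether stable instances are easy. We give an answer for every Boolean constraint satisfaction problem with hard and weighted soft constraints. Once unary soft constraints are allowed, each such problem falls on one side of an explicit criterion. Either it has an $O(\log n)$-certified algorithm, which solves $O(\log n)$-stable instances exactly, or no polynomial-time algorithm solves its $2^{(\log n)^c}$-stable instances unless $\NP=\RP$. Here $c>0$ is an absolute constant. If only the variables carry weights, a constant replaces $O(\log n)$. As a consequence, an NP-hard Boolean Max-CSP becomes easy under polylogarithmic stability exactly when its constraints are conjunctions of equations in at most two variables, as in Max Cut.

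The main lower bound concerns Maximum Independent Set. We show that $\Delta^c$-stable unweighted instances of maximum degree $\Delta$ are hard for every large constant $\Delta$, again unless $\NP=\RP$. The same holds for $k^c$-stable instances on $k$-colorable graphs, and for $k^c$-stable instances of Node Multiway Cut with $k$ terminals. These bounds apply to all algorithms, robust or not. They come from a probabilistically checkable proof in which almost every test that reads a wrong bit rejects, however few bits are wrong.
\end{abstract}

\section{Introduction}

A Boolean constraint satisfaction problem (CSP) asks for a $0/1$ assignment that obeys given hard constraints and satisfies soft constraints of the largest total weight. Maximum Independent Set (\MIS{}), Max Cut, Max 2SAT and Nearest Codeword all have this form. In the worst case these problems are well understood: classification theorems tell us, from the allowed constraints alone, which of them can be solved or approximated~\cite{Sch,Cre,KSTW}. In this paper we prove a classification theorem for the stable instances of Bilu and Linial~\cite{BL}.

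An assignment is \emph{feasible} if it obeys the hard constraints. For assignments $x,y$, let $\gain(x,y)$ be the weight of the soft constraints that $y$ satisfies and $x$ violates, and let $\loss(x,y)=\gain(y,x)$.

\begin{definition}[$\gamma$-stability~\cite{BL}]
An instance is $\gamma$-stable if it has a feasible assignment $x^*$ with $\loss(x^*,y)>\gamma\cdot\gain(x^*,y)$ for every feasible $y\ne x^*$.
\end{definition}

This says that $x^*$ remains the only optimum after each weight is multiplied by any number in $[1,\gamma]$. For \MIS{} the condition reads $w(I^*\setminus I)>\gamma\cdot w(I\setminus I^*)$. Our algorithms have a guarantee that also covers unstable inputs.

\begin{definition}[$\gamma$-certified algorithm~\cite{MM}]
A feasible assignment $x$ is $\gamma$-certified if $\gain(x,y)\le\gamma\cdot\loss(x,y)$ for every feasible $y$. An algorithm is $\gamma$-certified if it returns such an assignment on every feasible instance.
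\end{definition}

In a $\gamma$-stable instance, $x^*$ is the only $\gamma$-certified assignment.

\paragraph{Motivation.}
To judge stability as an explanation for easy inputs, one needs to know where it fails to help. Most known lower bounds concern \emph{robust} algorithms, which may never output a suboptimal solution, even on an unstable input. Such bounds leave open whether the stable instances themselves are hard. To show that they are, a reduction has to produce a stable instance. It must therefore control solutions that differ from the optimum in only a few places, and ordinary gap reductions say nothing about these.

\paragraph{Related Work.}
Makarychev, Makarychev and Vijayaraghavan~\cite{MMV} solve $O(\sqrt{\log n}\log\log n)$-stable instances of Max Cut. They also show that no amount of stability helps for Max $3$-Cut, where it is already hard to satisfy all the constraints. Lower bounds against robust algorithms for Vertex Cover and other problems appear in~\cite{AMM}.

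Our starting point is the work of Angelidakis, Awasthi, Blum, Chatziafratis and Dan~\cite{AABCD}. They solve \MIS{} at stability $\widetilde O(\Delta/\sqrt{\log\Delta})$ in maximum degree $\Delta$ and at stability $k-1$ on $k$-colorable graphs. They also solve $(k-1)$-stable Node Multiway Cut with $k$ terminals. Their lower bound of $n^{1/2-\eps}$ assumes the planted clique conjecture and uses dense graphs, so it does not apply when $\Delta$ or $k$ is a constant. Paradise~\cite{Par} constructed smooth and strong probabilistically checkable proofs (PCPs). These confirm a hypothesis of Friggstad, Khodamoradi and Salavatipour~\cite{FKS} and give hardness for bounded-occurrence 3SAT at stability $1+\eps_0$, for some $\eps_0>0$. The stability dichotomies of Wang and Yoshida~\cite{WY} concern a different notion, the sensitivity of algorithms.

Several of our tools are borrowed. Our PCP follows the three-level design of~\cite{ALMSS}, with robust composition and decoding in the manner of~\cite{BGHSV,DH}; the new part is the soundness property that we carry through the composition. We turn it into a graph as in~\cite{FGLSS} and reduce the degree as in~\cite{Tre}. The lower bound for Nearest Codeword adapts the power-sum reduction of OpenAI~\cite{OAI}, which Kudria and Luo~\cite{KL} have already equipped with a uniqueness argument for bounded distance decoding. We claim no novelty for that method. Our algorithm uses the iterative improvement scheme of~\cite{MMV,MM}, and the order on literals in Section~\ref{sec:prelim} is modeled on Takhanov's graph of label pairs~\cite{Tak}.

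\paragraph{Our results.}
Below, $c>0$ is an absolute constant, weights are polynomially bounded integers, and ``hard'' assumes only $\NP\ne\RP$.
\begin{itemize}
\item \textbf{A dichotomy:} We identify two obstructions, \emph{conflict} and \emph{parity}. A Boolean CSP with neither has an $O(\log n)$-certified algorithm. With either one, its $2^{(\log n)^c}$-stable instances are hard (Theorem~\ref{thm:main}). The variables may come in several sorts, so problems on colored graphs are included.

\item \textbf{Max-CSPs:} Among the NP-hard Boolean Max-CSPs, the easy side consists exactly of those whose constraints are conjunctions of equations $u=0$, $u=1$, $u=v$ and $u\ne v$ (Corollary~\ref{cor:maxcsp}). Max Cut is on the easy side, while Max 2SAT and Max 3Lin are on the hard side.

\item \textbf{Weights on variables:} If all soft constraints are unary, then constant stability suffices on the easy side. For these problems, polylogarithmic stability helps only when constant stability already does.

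\item \textbf{Bounded degree and small chromatic number:} \MIS{} and Vertex Cover are hard at stability $\Delta^c$ in maximum degree $\Delta$ and at stability $k^c$ on $k$-colorable graphs. Node Multiway Cut with $k$ terminals is hard at stability $k^c$ (Corollary~\ref{cor:mis}). The polynomial dependence on $\Delta$ and $k$ in~\cite{AABCD} is therefore necessary.
\end{itemize}
The dichotomy does not decide whether constant stability suffices for Max Cut, as Bilu and Linial conjectured. For \MIS{} on general graphs our factor is smaller than that of~\cite{AABCD}, but it rests on a worst-case assumption.

\paragraph{Organization of material.}
Section~\ref{sec:prelim} states the dichotomy. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:mis} proves the lower bound for \MIS{}, and Section~\ref{sec:csp} completes the classification. Section~\ref{sec:summary} lists open problems. The algebraic constructions are in the Appendix.

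\section{Preliminaries and definitions}\label{sec:prelim}

A \emph{language} $\Gamma$ consists of a finite set of \emph{sorts}, a finite set of hard relations and a finite set of soft relations. All relations are Boolean, and each coordinate has a sort. An instance has $n$ variables, each of some sort, and constraints that apply the relations to variables of the matching sorts. Soft constraints have positive integer weights. Except in Corollary~\ref{cor:maxcsp}, we assume that the unary relations $\{0\}$ and $\{1\}$ of every sort are soft relations.

A variable may be repeated in a constraint. We may thus assume that both sets of relations are closed under identifying coordinates of equal sort, and regard each constraint as a relation on distinct variables. A relation is \emph{definable} if it is a projection of the solution set of some constraints from $\Gamma$, hard or soft, together with equalities between variables of equal sort.

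A \emph{literal} is a pair $p=(\text{sort},\text{bit})$, and $\bar p$ is the literal with the same sort and the other bit. We view the value of a variable as a literal. We write
\begin{itemize}
\item $p\to q$ (an \emph{arrow}) if the three-tuple relation ``$u=p$ implies $v=q$'' is definable;
\item $p\leftrightarrow q$ (a \emph{tie}) if the two-tuple relation ``$u=p$ if and only if $v=q$'' is definable;
\item $p\preceq q$ if $p\to q$ or $p\leftrightarrow q$, and $p\prec q$ if $p\preceq q$ but not $q\preceq p$.
\end{itemize}
Composing relations shows that $\preceq$ is a preorder, and that a chain containing an arrow composes to an arrow. Also, $p\to q$ implies $\bar q\to\bar p$, and likewise for ties. A set $U$ of literals is an \emph{up-set} if $p\in U$ and $p\preceq q$ imply $q\in U$. A coordinate $i$ of a tuple $t\in R$ is \emph{sensitive} if flipping $t_i$ gives a tuple outside $R$.

\begin{definition}[conflict and parity]
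The language $\Gamma$ has a \emph{conflict} if some tuple $t$ of a soft relation has sensitive coordinates $i,j$, possibly equal, with $t_i\to\bar t_j$. It has \emph{parity} if $u+v+w=0 \pmod 2$ is definable on three variables of one sort.
\end{definition}

Since the unary relations are soft, every arrow $p\to\bar p$ is a conflict. The edge constraint of \MIS{} is such an arrow.

We call a class of instances \emph{hard} if a randomized polynomial-time algorithm that finds their optima would imply $\NP=\RP$. By the theorem of Valiant and Vazirani~\cite{VV}, it is hard in this sense to find the satisfying assignment of a 3CNF formula that has exactly one.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for every language $\Gamma$.
\begin{enumerate}
\item If $\Gamma$ has neither a conflict nor parity, then it has an $O(\log n)$-certified algorithm. If moreover all soft relations are unary, it has an $O(1)$-certified algorithm. Both algorithms are always correct, and their expected running time is polynomial in $n$ and the total weight. The implied constants depend on $\Gamma$.
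\item Otherwise, the $2^{(\log n)^c}$-stable instances of $\Gamma$ are hard, even with polynomially bounded weights.
\end{enumerate}
\end{theorem}

We need two facts about the languages of Part~1. A \emph{prime clause} of a relation is a disjunction of literals, on distinct coordinates, that holds throughout the relation and is minimal with this property. Every relation is the conjunction of its prime clauses.

\begin{lemma}\label{lem:clause}
Suppose that $\Gamma$ has neither a conflict nor parity. Let $\ell_1\vee\dots\vee\ell_k$ be a prime clause of a definable relation $R$.
\begin{enumerate}
\item Let $k=2$. The projection of $R$ to the two coordinates is the relation of the arrow $\bar\ell_1\to\ell_2$ if some tuple satisfies both literals, and that of the tie $\bar\ell_1\leftrightarrow\ell_2$ otherwise.
\item Let $k\ge3$. Then $\bar\ell_i\to\ell_j$ and $\bar\ell_i\prec\ell_j$ for all $i\ne j$.
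\end{enumerate}
\end{lemma}
\begin{proof}
Record each tuple by the truth values of $\ell_1,\dots,\ell_k$. By minimality, every unit vector occurs and the zero vector does not. This proves the first part.

For $k\ge3$, fixing all but two literals to false gives $\bar\ell_i\preceq\ell_j$ for all $i\ne j$. It remains to exclude $\ell_j\preceq\bar\ell_i$, which also excludes a tie. Suppose that $\ell_2\preceq\bar\ell_1$, and let $Q\subseteq\{0,1\}^3$ be obtained by fixing $\ell_4,\dots,\ell_k$ to false. No step of the chain $\bar\ell_3\preceq\ell_2\preceq\bar\ell_1\preceq\ell_3$ can be an arrow, since $\bar\ell_3\to\ell_3$ would be a conflict. Hence $011,101\notin Q$. In particular $\ell_3\preceq\bar\ell_1$, and the same argument with $2$ and $3$ exchanged gives $110\notin Q$.

So $Q$ is $\{100,010,001\}$, possibly together with $111$, and $\bar\ell_i\leftrightarrow\ell_j$ for all distinct $i,j\le3$. These ties link each of $\ell_1,\ell_2,\ell_3$ to both $\ell_1$ and $\bar\ell_1$. On the sort of $\ell_1$ we can therefore define either $u+v+w=0$ or ``exactly one of $u,v,w$ is $1$''. The latter defines every Boolean relation~\cite{Sch}. In both cases $\Gamma$ has parity, a contradiction.
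\end{proof}

\begin{lemma}\label{lem:mix}
Suppose that $\Gamma$ has neither a conflict nor parity. Let $U$ be an up-set, let $R$ be definable and let $x,y\in R$. Put $z_i=y_i$ if $y_i\in U$, and $z_i=x_i$ otherwise. Then $z\in R$.
\end{lemma}
\begin{proof}
Suppose that $z$ violates a prime clause. Let $x$ satisfy its literal $\ell_i$ and let $y$ satisfy its literal $\ell_j$. Since $z_i\ne x_i$, we have $y_i=\bar\ell_i\in U$, and so $i\ne j$. Lemma~\ref{lem:clause} gives $\ell_j\in U$. Then $z_j=y_j=\ell_j$, a contradiction.
\end{proof}

\section{Certified algorithms for languages without conflict or parity}\label{sec:alg}

In this section $\Gamma$ has neither a conflict nor parity. Let $r\ge2$ bound the arities and let $H$ be the number of literals. The algorithm starts from a feasible assignment and improves it until it is certified.

\begin{lemma}\label{lem:feasible}
A feasible assignment can be found in polynomial time, if one exists.
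\end{lemma}
\begin{proof}
Call a sort \emph{symmetric} if $p\preceq\bar p$ for one of its literals. This must be a tie. If $p$ has a symmetric sort and $p\preceq q$, then $\bar q\preceq\bar p\preceq p\preceq q$. So $q$ has a symmetric sort, and $q\preceq\bar q\preceq p$. By Lemma~\ref{lem:clause}, a prime clause that involves a symmetric sort involves only such sorts and has at most two literals. These clauses form a separate 2SAT instance.

For the other sorts we build an up-set $U$ containing exactly one literal of each. While some sort is undecided, pick one of its literals $p$ and add all $q\succeq p$. We never obtain both $q$ and $\bar q$, since this would give $p\preceq\bar p$ or show that $\bar p$ was already in $U$. By Lemma~\ref{lem:clause}, each remaining prime clause has at most one literal outside $U$. After renaming, these clauses form a Horn instance.
\end{proof}

\subsection{The structure of improving moves}

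Fix a feasible assignment $x$. Let $x^S$ be $x$ with the variables of $S$ flipped, and let $p_v$ be the literal that $v$ takes when flipped. An up-set $U$ is \emph{safe} if there is no arrow $p\to\bar q$ with $p,q\in U$. For a safe $U$, put $V_U=\{v:p_v\in U\}$. A variable $v\in V_U$ is \emph{upper} if $q\to p_v$ for some $q\in U$, and \emph{lower} otherwise. We first describe the moves that keep a constraint satisfied.

\begin{lemma}\label{lem:rules}
Let $U$ be safe and let $C$ be a constraint satisfied by $x$. There are at most $3^r$ \emph{rules} such that, for $S\subseteq V_U$, the assignment $x^S$ satisfies $C$ exactly when $S$ obeys them all. Each rule is one of the following:
\begin{enumerate}
\item an equality ``$u\in S$ if and only if $v\in S$'', where $u,v$ are lower and $p_u\leftrightarrow p_v$;
\item an implication ``if $v\in S$ then $B\cap S\ne\emptyset$'', where $v\in V_U$ and $B$ is a possibly empty set of at most $r$ upper variables. Here $p_v\preceq p_u$ for all $u\in B$, and $p_v\prec p_u$ if $|B|\ge2$.
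\end{enumerate}
\end{lemma}
\begin{proof}
Consider a prime clause of $C$. If $x$ satisfies it through a variable outside $V_U$, no rule is needed. Otherwise it contains $\bar p_v$ for some $v\in V_U$. A second literal true under $x$ would be $\bar p_{v'}$ with $v'\in V_U$. Lemma~\ref{lem:clause} would then give $p_v\to\bar p_{v'}$, contradicting safety. So the other literals are $p_u$, for $u$ in some set $B$, and the lemma gives the stated order relations. In particular $B\subseteq V_U$.

If $p_v\to p_u$ for all $u\in B$, the clause is an implication of the required form. Otherwise $B=\{u\}$ and $C$ ties $u$ to $v$. Then $u,v$ are both upper or both lower. We use the implication in the first case and the equality in the second.
\end{proof}

Now let $C$ be a soft constraint violated by $x$. A \emph{pattern} of $C$ is a pair $P=(A,A')$ of disjoint sets of its variables in $V_U$ with two properties: all of $A'$ is lower, and $x^S$ satisfies $C$ whenever $A\subseteq S\subseteq V_U\setminus A'$. Such a set $S$ \emph{realizes} $P$. A constraint has at most $3^r$ patterns, and $A$ is never empty. A pattern never asks an upper variable to stay unflipped. The next lemma shows that this restriction costs nothing.

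\begin{lemma}\label{lem:pattern}
Let $C$ be a soft constraint violated by $x$ and satisfied by $y$. There is a safe $U$ such that $S=\{v\in V_U:y_v\ne x_v\}$ realizes a pattern of $C$.
\end{lemma}
\begin{proof}
Among the variables where $x$ and $y$ differ, take a minimal set $A_0$ such that $t=x^{A_0}$ satisfies $C$. Every variable of $A_0$ is sensitive at $t$. Let $U$ be the up-set generated by $\{p_a:a\in A_0\}$. It is safe, since otherwise $p_a\to\bar p_{a'}$ for some $a,a'\in A_0$, which is a conflict. Lemma~\ref{lem:mix}, applied to $t$ and $y$, shows that $x^S$ satisfies $C$.

Let $A$ consist of the variables of $C$ in $S$, and let $A'$ consist of its lower variables outside $S$. Suppose that $A\subseteq S'\subseteq V_U\setminus A'$ and that $x^{S'}$ violates a prime clause of $C$. Since $x^S$ satisfies this clause, it contains $\bar p_v$ for some $v\in S'\setminus S$. This variable is upper, so $p_a\to p_v$ for some $a\in A_0$.

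No other variable $u$ of the clause lies in $S'$. Indeed, its literal would be $\bar p_u$, and $p_a\to p_v\preceq\bar p_u$ contradicts safety. So $t$ and $x^{S'}$ agree on the rest of the clause, and flipping $v$ in $t$ violates it. Thus $a$ and $v$ are both sensitive at $t$, and $t_a=p_a\to p_v=\bar t_v$. This is a conflict.
\end{proof}

\subsection{A linear program and its rounding}

For each safe $U$ we use the LP of Figure~\ref{fig:lp}. The variable $m_v$ indicates that $v\in V_U$ is flipped, $e_C$ that the constraint $C$ is lost, and $g_P$ that the pattern $P$ is realized. The weight $w_P$ is that of the constraint of $P$. The integer $\lambda$ is chosen below.

\begin{figure}[ht]
\begin{align*}
\max:\quad&\sum_P w_Pg_P-\lambda\sum_{C\text{ soft, satisfied by }x}w_Ce_C\\
\text{s.t.:}\quad&m_v-\textstyle\sum_{u\in B}m_u\le e_C&&\text{for each implication $(v,B)$ of $C$},\\
&|m_u-m_v|\le d(u,v)\le e_C&&\text{for each equality $(u,v)$ of $C$},\\
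&e_C=0&&\text{for each hard $C$},\\
&g_P\le m_v&&\text{for $P=(A,A')$ and $v\in A$},\\
&g_P\le d(u,v)&&\text{for $P=(A,A')$, lower $u\in A$ and $v\in A'$}.
\end{align*}
\caption{The program $\mathrm{LP}(x,U)$. All variables lie in $[0,1]$, and $d$ is a pseudometric on the lower variables.}
\label{fig:lp}
\end{figure}

\begin{lemma}\label{lem:lp}
If $x$ is not $(2^H\lambda)$-certified, then $\mathrm{LP}(x,U)$ has value at least $1$ for some safe $U$.
\end{lemma}
\begin{proof}
Take a feasible $y$ with $\gain(x,y)>2^H\lambda\cdot\loss(x,y)$. Lemma~\ref{lem:pattern} assigns a safe up-set to each gained constraint. There are at most $2^H$ up-sets, so some $U$ receives weight more than $\lambda\cdot\loss(x,y)$. Let $S=\{v\in V_U:y_v\ne x_v\}$. By Lemma~\ref{lem:mix}, $x^S$ satisfies every constraint that both $x$ and $y$ satisfy. The indicators of the move $S$, with $d(u,v)=|m_u-m_v|$, therefore form an LP solution. Its value is a positive integer.
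\end{proof}

The rounding uses the theorem of Fakcharoenphol, Rao and Talwar~\cite{FRT}. For a pseudometric $d$ on $n$ points, it samples in polynomial time an ultrametric $d'\ge d$ with $\E[d'(u,v)]\le\beta\cdot d(u,v)$ for all $u,v$, where $\beta=O(\log n)$. Points at distance zero are identified.

\begin{algorithm}[ht]
\begin{enumerate}
\item Sample $d'$, and pick $\tau$ uniformly from $(0,1]$.
\item Partition the lower variables into the classes of the relation $d'(u,v)<\tau$. Mark each class independently with probability $1/2$.
\item Let $h(v)$ be the number of literals $q\prec p_v$. Return the set $S$ of all $v\in V_U$ that satisfy $m_v\ge\tau r^{-h(v)}$ and are upper or lie in a marked class.
\end{enumerate}
\caption{Rounding a solution of $\mathrm{LP}(x,U)$}
\label{alg:round}
\end{algorithm}

\begin{lemma}\label{lem:round}
Let $\alpha=3^r(r^H+\beta)$. Algorithm~\ref{alg:round} realizes each pattern $P$ with probability at least $2^{-r}g_P$. It loses each constraint $C$ satisfied by $x$ with probability at most $\alpha e_C$. If all soft relations are unary and we mark every class instead, the same holds with $\alpha=3^rr^H$.
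\end{lemma}
\begin{proof}
Let $P=(A,A')$ and suppose that $\tau\le g_P$. Then every variable of $A$ passes its threshold, and no class meets both $A$ and $A'$. So $P$ is realized once at most $r$ classes receive the right marks.

We now bound the probability that a rule of $C$ fails. If an implication $(v,B)$ fails, then $m_u<\tau r^{-h(u)}$ for all $u\in B$, since these variables are upper. We have $h(u)\ge h(v)$, with strict inequality if $|B|\ge2$. Hence
\[
\sum_{u\in B}m_u<\tau r^{-h(v)}\le m_v,
\]
which has probability at most $r^He_C$. For an equality $(u,v)$ we have $h(u)=h(v)$. It fails only if the common threshold separates $m_u$ from $m_v$, or if $\tau\le d'(u,v)$. This has probability at most $(r^H+\beta)e_C$. We finish with a union bound over the rules.

If all soft relations are unary, then every pattern has $A'=\emptyset$. Marking every class does no harm to the patterns, and it removes the term $\beta$.
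\end{proof}

We set $\lambda=\lceil6^r\alpha\rceil$ and combine the lemmas in Algorithm~\ref{alg:main}.

\begin{algorithm}[ht]
\begin{enumerate}
\item Find a feasible $x$ by Lemma~\ref{lem:feasible}.
\item Solve $\mathrm{LP}(x,U)$ for every safe $U$. If all the values are below $1$, return $x$.
\item Take a solution of value at least $1$, and round it repeatedly until $x^S$ is feasible and has larger weight than $x$. Set $x:=x^S$ and go to Step~2.
\end{enumerate}
\caption{The certified algorithm}
\label{alg:main}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part 1]
The output is $(2^H\lambda)$-certified by Lemma~\ref{lem:lp}. In Step~3, Lemma~\ref{lem:round} shows that $x^S$ is feasible with probability $1$. Since a constraint has at most $3^r$ patterns, the expected increase in weight is at least
\[
6^{-r}\sum_Pw_Pg_P-\alpha\sum_Cw_Ce_C\ \ge\ 6^{-r}.
\]
If the total weight is $W$, each trial thus succeeds with probability at least $6^{-r}/W$. There are at most $W$ improvements.
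\end{proof}

\section{Computational hardness of stable instances of \MIS{}}\label{sec:mis}

We first construct a PCP with a strong form of soundness, and then turn it into a stable graph of small degree.

\subsection{Lossless verifiers}

A \emph{verifier} has a finite set of positions and a finite list $\Omega$ of tests. Each test $\omega$ has a sequence of $L$ positions, possibly with repetitions, and a set $\Acc_\omega\subseteq\{0,1\}^L$ of accepted words. A \emph{table} $\pi$ assigns a bit to each position, and $\pi_\omega$ is the word that $\omega$ reads. We write $\dist$ for relative Hamming distance, and put $D(\pi,\pi')=\E_\omega[\dist(\pi_\omega,\pi'_\omega)]$ for a uniform test $\omega$.

\begin{definition}[lossless verifier]
A verifier is $(\eps,\delta)$-lossless at a table $\pi^*$ if every test accepts $\pi^*$ and every table $\pi$ satisfies
\[
\Pr_\omega\big[\text{some }a\in\Acc_\omega\setminus\{\pi^*_\omega\}\text{ has }\dist(a,\pi_\omega)\le\eps\big]\ \le\ \delta\cdot D(\pi,\pi^*).
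\]
\end{definition}

The right side is at most $\delta$ times the probability of reading a wrong bit. So at most a $\delta$ fraction of the tests that read a wrong bit accept. A smooth and strong PCP only makes some fixed fraction of them reject. Repeating such a verifier does not help, because when errors are rare a repeated test that meets one usually meets only one.

A verifier has \emph{complexity} $S$ if each test comes with a circuit $C_\omega$ of size at most $S$, inputs included, and an injective $\F_2$-linear map $M_\omega$ such that $\Acc_\omega=\{M_\omega y:C_\omega(y)=1\}$. We call $y$ the \emph{description} of the word $M_\omega y$.

\begin{definition}[decoder]
Let $C$ be a circuit, let $M$ be a linear map from its inputs to $\{0,1\}^L$, and let $s\ge0$. An $(\eps,\delta)$-decoder has a set of positions, a set $\mathcal G$ of tables, and a table $g_y\in\mathcal G$ for each $y$ with $C(y)=1$. For each $(i_1,\dots,i_s)\in[L]^s$ it has a verifier on these positions. These verifiers have the same number of tests and the same word length, and each single query is uniformly distributed. Every accepted word has an \emph{output} in $\{0,1\}^s$, which is a linear function of its description. Each of the verifiers satisfies the following for every table $\Pi$.
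\begin{enumerate}
\item[(D1)] Every test accepts $g_y$, with output $((My)_{i_1},\dots,(My)_{i_s})$.
\item[(D2)] Let $g\in\mathcal G$ and $\dist(\Pi,g)=\rho\le1/16$. With probability at least $1-\delta\rho$, no accepted word other than $g_\omega$ is within distance $\eps$ of $\Pi_\omega$.
\item[(D3)] Let $\dist(\Pi,g_y)>1/16$ for all $y$ with $C(y)=1$. With probability at least $1-\delta$, no accepted word is within distance $\eps$ of $\Pi_\omega$.
\end{enumerate}
\end{definition}

The next lemma is proved in Appendix~\ref{app:decoders}, using Reed-Muller and Hadamard codes.

\begin{lemma}\label{lem:decoders}
Let $C$ have size at most $S$, and let $0<\delta\le1/2$. The following decoders exist. Their sizes depend only on the numerical parameters, and each of their verifiers can be built in time polynomial in its size and that of $(C,M)$.
\begin{enumerate}
\item For every integer $h\ge2$, a $(1/300,\delta)$-decoder with $q^{O(m)}$ positions and tests, word length at most $q^4$ and complexity $\poly(m,h,s,\log q)$. Here $m=O(1+\log(SL)/\log h)$ and $q=O((mh+s)^2/\delta)$.
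\item A $(0,\delta)$-decoder with $2^{O(S^2\log(1/\delta))}$ positions and tests. Its word length and its number of accepted words per test are at most $2^s\delta^{-O(1)}$, and these words are listed explicitly.
\end{enumerate}
\end{lemma}

We \emph{compose} an outer verifier with decoders as follows. Each outer test $\omega$ gets a decoder for $(C_\omega,M_\omega)$ on fresh positions, all with the same sizes and with word length $L'$. A new test picks $\omega$, uniform indices $i_1,\dots,i_s$, and a test of the corresponding verifier of the decoder. It reads $s$ copies of the queries of this inner test, followed by $L'$ copies of the queries of $\omega$ numbered $i_1,\dots,i_s$. It accepts $s$ copies of an accepted inner word followed by $L'$ copies of that word's output. The new verifier has the complexity of the decoders.

\begin{lemma}\label{lem:compose}
Let the outer verifier be $(\eps,\delta_1)$-lossless at $\pi^*$, with $\eps>0$. Compose it with $(\eps',\delta)$-decoders, where $\eps'\le\eps/2$ and $s\ge8\ln(1/\delta)/\eps$. The result is $(\eps'/2,\,64\delta+2\delta_1)$-lossless at an extension of $\pi^*$.
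\end{lemma}
\begin{proof}
Let $y_\omega$ be the description of $\pi^*_\omega$. We extend $\pi^*$ by the tables $g_{y_\omega}$. By (D1), every new test accepts this extension.

Take any table, with outer part $\pi$ and inner parts $\Pi^\omega$, and let $\rho_\omega=\dist(\Pi^\omega,g_{y_\omega})$. Its distance from the extension of $\pi^*$, measured by the new verifier, is
\[
D'=\tfrac12\big(\E_\omega[\rho_\omega]+D(\pi,\pi^*)\big).
\]
Say that a test is \emph{fooled} if the event in the definition of losslessness occurs. If a new test is fooled, then some accepted inner word, other than that of $g_{y_\omega}$, is within $\eps'$ of the inner bits read. Moreover, its output is within $\eps'$ of the outer bits read.

Fix an outer test $\omega$ that is not fooled by $\pi$. We claim that the new test is fooled with probability at most $32\delta\rho_\omega$. If $\rho_\omega\le1/16$, this follows from (D2). If $\Pi^\omega$ is at distance more than $1/16$ from every $g_y$, it follows from (D3). In the remaining case, $\rho_\omega>1/16$ and $\Pi^\omega$ is within $1/16$ of some $g_y$ with $y\ne y_\omega$. By (D2), except with probability $\delta$, the inner word must be that of $g_y$. Its output is then a random sample of $s$ bits of $M_\omega y$. Since $\omega$ is not fooled, $\dist(M_\omega y,\pi_\omega)>\eps$. By the Chernoff bound, the sample has distance at most $\eps/2$ with probability at most $e^{-\eps s/8}\le\delta$. The total is $2\delta\le32\delta\rho_\omega$, as claimed.

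So a new test is fooled with probability at most $32\delta\,\E_\omega[\rho_\omega]+\delta_1D(\pi,\pi^*)\le(64\delta+2\delta_1)D'$.
\end{proof}

\begin{theorem}\label{thm:pcp}
There is a constant $c_0>0$ with the following property. Given a uniquely satisfiable 3CNF formula of size $n$ and an integer $2\le\gamma\le2^{(\log n)^{c_0}}$, one can build in time $\poly(n)$ a verifier that is $(0,\frac1{8\gamma})$-lossless at some table $\pi^*$. Its word length and its number of accepted words per test are $\gamma^{O(1)}$. The satisfying assignment can be read from the words $\pi^*_\omega$ in polynomial time.
\end{theorem}
\begin{proof}
Let $\delta=1/(2048\gamma)$ and $h_1=\lceil\log n\rceil/\delta$. Start with the first decoder of Lemma~\ref{lem:decoders} for the circuit of the formula, with $M$ the identity, $s=0$ and $h=h_1$. There is only one table $g_y$, so (D2) and (D3) show that its verifier is $(1/300,16\delta)$-lossless. Here $q=\poly(h_1)$ and $m=O(\log n/\log h_1)$. The verifier thus has size $\poly(n)$, and its word length and complexity are $\poly(h_1)$.

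Compose it with the first decoder, now with $h=2$, $\eps'=1/600$ and $s=O(\log(1/\delta))$. The result is $(1/1200,96\delta)$-lossless. Its word length is $\poly(h_1)$, its complexity is $\poly(\log h_1)$, and its size has grown by a factor $2^{O(\log^2h_1)}$.

Finally compose with the second decoder, again with $s=O(\log(1/\delta))$. The result is $(0,256\delta)$-lossless. Its word length and its number of accepted words per test are $\delta^{-O(1)}$, and its size has grown by a factor $2^{\poly(\log h_1)}$. Since $\log h_1=O((\log n)^{c_0})$, this factor is $\poly(n)$ for a small enough $c_0$. Every position of the first table is read by some final test, and that table encodes the satisfying assignment.
\end{proof}

\subsection{Stable instances on bounded-degree graphs}

\begin{theorem}\label{thm:mis}
Given a formula and $\gamma$ as in Theorem~\ref{thm:pcp}, one can build in time $\poly(n)$ an unweighted $\gamma$-stable instance of \MIS{} with maximum degree $\gamma^{O(1)}$. The satisfying assignment can be read from its maximum independent set in polynomial time.
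\end{theorem}
\begin{proof}
Take the verifier of Theorem~\ref{thm:pcp}, with word length $L$ and at most $K$ accepted words per test. An \emph{occurrence} of a position $\sigma$ is a pair $(\omega,i)$ such that the $i$-th query of $\omega$ is $\sigma$. Let $\eta=1/(8\gamma L)$. On the $N_\sigma$ occurrences of $\sigma$, place a regular multigraph of degree $\poly(1/\eta)$ whose nontrivial normalized eigenvalues are at most $\eta$ in absolute value. Powers of constant-degree expanders give such graphs~\cite{HLW}. By the expander mixing lemma, if two sets of densities $a$ and $b$ have no edge between them, then
\begin{equation}\label{eq:mix}
ab\le\eta^2(1-a)(1-b).
\end{equation}

The vertices of our graph are the pairs $(\omega,z)$ with $z\in\Acc_\omega$. We join any two vertices with the same test. We also join $(\omega,z)$ to $(\omega',z')$ if $z_i\ne z'_{i'}$ for some adjacent occurrences $(\omega,i)$ and $(\omega',i')$. Vertices with loops are deleted. The degree is at most $K+KL\cdot\poly(1/\eta)=\gamma^{O(1)}$. The set $I^*=\{(\omega,\pi^*_\omega):\omega\in\Omega\}$ is independent.

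Let $I\ne I^*$ be an independent set. It \emph{chooses} at most one word for each test. Let $\Omega_0$ be the set of tests for which it does not choose $\pi^*_\omega$, and let $\Omega_1\subseteq\Omega_0$ be those for which it chooses another word. Then $|I^*\setminus I|=|\Omega_0|>0$ and $|I\setminus I^*|=|\Omega_1|$.

For a position $\sigma$, let $a_\sigma$ and $b_\sigma$ be the fractions of its occurrences at which $I$ chooses the bit $1-\pi^*(\sigma)$ and the bit $\pi^*(\sigma)$, respectively. Let $u_\sigma$ be the fraction that belong to tests in $\Omega_0$. Then $u_\sigma\ge1-b_\sigma$ and $\sum_\sigma N_\sigma u_\sigma=L|\Omega_0|$. Since $I$ is independent, \eqref{eq:mix} holds for $a_\sigma$ and $b_\sigma$. If $b_\sigma\ge1/2$, it gives $a_\sigma\le2\eta^2u_\sigma$. Otherwise $u_\sigma>1/2$, and it gives $\min(a_\sigma,b_\sigma)\le\eta$. In both cases
\begin{equation}\label{eq:minority}
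\min(a_\sigma,b_\sigma)\le2\eta u_\sigma.
\end{equation}

Let $\pi$ be the table that differs from $\pi^*$ exactly where $a_\sigma>b_\sigma$. Such positions have $u_\sigma>1/2$, so $D(\pi,\pi^*)\le2|\Omega_0|/|\Omega|$. By \eqref{eq:minority}, at most $2\eta L|\Omega_0|$ tests have a chosen word different from $\pi_\omega$. For every other test in $\Omega_1$, the word $\pi_\omega$ is accepted and differs from $\pi^*_\omega$. Losslessness now gives
\[
|\Omega_1|\ \le\ 2\eta L|\Omega_0|+\frac1{8\gamma}\cdot2|\Omega_0|\ =\ \frac{|\Omega_0|}{2\gamma}.
\]
Hence $|I^*\setminus I|>\gamma\,|I\setminus I^*|$.
\end{proof}

\begin{corollary}\label{cor:mis}
For some $c>0$ and all sufficiently large constants $\Delta$ and $k$, the following unweighted instances are hard:
\begin{enumerate}
\item $2^{(\log n)^c}$-stable instances of \MIS{} on $n$ vertices;
\item $\Delta^c$-stable instances of \MIS{} of maximum degree at most $\Delta$;
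\item $k^c$-stable instances of \MIS{} on $k$-colorable graphs, even when a coloring is given;
\item $k^c$-stable instances of Node Multiway Cut with $k$ terminals.
\end{enumerate}
The first three statements also hold for Vertex Cover.
\end{corollary}
\begin{proof}
The first two follow from Theorem~\ref{thm:mis}, and the third follows by coloring greedily with $\Delta+1$ colors. Taking complements of solutions preserves stability, which gives the claims for Vertex Cover. In Node Multiway Cut we delete the fewest non-terminals so that no two terminals remain connected. Add a terminal for each color and join it to the vertices of that color. The multiway cuts of this graph are exactly the vertex covers of the original one.
\end{proof}

\section{Stable instances of Boolean CSPs}\label{sec:csp}

\subsection{Languages with a conflict or parity}

For parity we need a second hard problem. In \emph{Nearest Codeword}, written in syndrome form, the hard constraints are linear equations over $\F_2$, and each variable has a soft constraint of weight $1$ asking it to be $0$. The following theorem is proved in Appendix~\ref{app:ncp}.

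\begin{theorem}\label{thm:ncp}
Given a uniquely satisfiable 3CNF formula of size $n$ and an integer $\gamma\ge1$, one can build in time $\poly(n,\gamma)$ a $\gamma$-stable instance of Nearest Codeword. The satisfying assignment can be read from its optimum in polynomial time.
\end{theorem}

Definitions of relations use auxiliary variables, whose values need not be unique. The next lemma breaks these ties without losing stability.

\begin{lemma}\label{lem:gadget}
Fix finitely many definable relations, none of which forces two coordinates to be equal. Let $\gamma$ be an integer, and take a $\gamma$-stable instance with these hard relations and with soft relations from $\Gamma$. In polynomial time it can be turned into a $\gamma$-stable instance of $\Gamma$ whose optimum extends the original one. The total weight grows by a factor $\poly(n,\gamma)$.
\end{lemma}
\begin{proof}
Replace each hard constraint by a gadget that defines it, with its own auxiliary variables. Equalities inside a gadget are removed by identifying variables. Give the $j$-th auxiliary variable of each gadget a soft constraint of weight $(\gamma+1)^j$ asking it to be $0$, and let $t$ be the total of these weights. Multiply the original weights by $\gamma t+1$. Finally, give each gadget constraint that uses a soft relation a weight larger than $\gamma$ times the total weight assigned so far.

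Extend the optimum $x^*$ so that, in each gadget, all gadget constraints hold and the auxiliary weight is largest. Consider a feasible $y\ne x^*$. If $y$ violates a gadget constraint, this loss alone exceeds $\gamma$ times any gain. Otherwise, suppose that $y$ changes an original variable. In the original instance the loss exceeds $\gamma$ times the gain by at least $1$. After scaling the margin is $\gamma t+1$, which covers any auxiliary gain.

It remains to consider a $y$ that changes only auxiliary variables. In each gadget that it changes, the largest changed index $j$ gives a loss, by our choice of $x^*$. This loss is $(\gamma+1)^j>\gamma\sum_{1\le i<j}(\gamma+1)^i$, which is at least $\gamma$ times the gain in that gadget.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part 2]
Take a uniquely satisfiable formula of size $n$ and let $\gamma=\lfloor2^{(\log n)^{c_0}}\rfloor$. We build a $\gamma$-stable instance of size $\poly(n)$ to which Lemma~\ref{lem:gadget} applies. This proves the theorem with $c=c_0/2$.

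If $\Gamma$ has parity, use Theorem~\ref{thm:ncp}. Split each equation into constraints $u+v+w=0$ and constants, with new variables for the partial sums. The new variables are determined by the old ones, so stability is preserved.

Now suppose that $\Gamma$ has a conflict, and let $G$ be the graph of Theorem~\ref{thm:mis}, with $N$ vertices and optimum $I^*$. If there is an arrow $p\to\bar p$, we encode $G$ directly: the soft constraints are $v=p$, and each edge carries the arrow.

Otherwise the conflict is given by a soft relation $R$, a tuple $t$ and distinct sensitive coordinates $i,j$. Put $p=t_i$ and $q=t_j$, and fix the other coordinates of $R$ to their values in $t$. The resulting binary relation contains $(p,q)$, but not $(\bar p,q)$ or $(p,\bar q)$. It does not contain $(\bar p,\bar q)$ either, since then $p\to\bar q\leftrightarrow\bar p$. Using variables fixed by hard constraints, we thus have the soft constraint ``$a=p$ and $b=q$''.

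For each vertex $u$, create variables $a_u,b_u$ with this soft constraint, of weight $2\gamma N+1$. Add soft constraints $a_u=\bar p$ and $b_u=\bar q$ of weight $1$. For each edge $uv$, oriented arbitrarily, add the hard constraint ``$a_u=p$ implies $b_v=\bar q$''. Let $x^*$ set $(a_u,b_u)=(p,q)$ for $u\in I^*$, and $(\bar p,\bar q)$ for the other vertices.

In a feasible $y\ne x^*$, the satisfied heavy constraints form an independent set $I$. If $I=I^*$, then $y$ has positive loss and no gain. Otherwise $|I^*\setminus I|\ge\gamma|I\setminus I^*|+1$. The heavy constraints then give a margin of $2\gamma N+1$, while the light ones gain at most $2N$. So the instance is $\gamma$-stable.
\end{proof}

\subsection{Languages with one sort}

With one sort, the criterion becomes a short list. Call a relation \emph{cut-like} if it is a conjunction of equations $u=0$, $u=1$, $u=v$ and $u\ne v$. Call it \emph{supermodular} if its indicator $f$ satisfies $f(x)+f(y)\le f(x\wedge y)+f(x\vee y)$.

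\begin{corollary}\label{cor:onesort}
Let $\Gamma$ have one sort.
\begin{enumerate}
\item If the hard relations are closed under $\wedge$ and $\vee$ and the soft relations are supermodular, then all instances can be solved in polynomial time.
\item If all relations are cut-like, then there is an $O(\log n)$-certified algorithm.
\item In every other case, $2^{(\log n)^c}$-stable instances are hard.
\end{enumerate}
\end{corollary}
\begin{proof}
The first case is submodular minimization over a lattice of sets. In the second, every definable relation is cut-like, so there is no arrow and no parity.

Conversely, suppose that $\Gamma$ has neither a conflict nor parity. A prime clause with three or more literals would contain two equal ones, giving an arrow $\bar\ell\to\ell$ by Lemma~\ref{lem:clause}. For the same reason, a prime clause with two equal literals comes from a projection $u\ne v$. So every relation is a conjunction of constants, disequalities and implications.

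If some relation is not cut-like, then it has a three-tuple implication as a projection, so $1\to1$. Then $u\ne v$ is not definable, and all relations are closed under $\wedge$ and $\vee$. It suffices to check supermodularity on each two-dimensional face of the cube. By closure, it can fail there only if the relation contains one of $01,10$ and no other point of the face. That tuple has a sensitive $1$ and a sensitive $0$, which together with $1\to1$ is a conflict. So we are in the first case.
\end{proof}

Finally we consider Max-CSPs, which have no hard constraints and need not have unary ones. If all relations are closed under complementation, as for Max Cut, an assignment and its complement count as the same solution.

\begin{corollary}\label{cor:maxcsp}
Let $\Gamma$ be any finite set of nonempty Boolean relations, all of them soft. If they all contain the all-$0$ tuple, or all contain the all-$1$ tuple, or are all supermodular, then the problem can be solved in polynomial time. If they are all cut-like, it has an $O(\log n)$-certified algorithm. Otherwise its $2^{(\log n)^c}$-stable instances are hard.
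\end{corollary}
\begin{proof}
Only the last claim needs an argument. By Corollary~\ref{cor:onesort} it holds once unary constraints are added, so we show how to simulate them in a $\gamma$-stable instance.

Add variables $z_0,z_1$. For each $R\in\Gamma$ and $t\in R$, add the constraint $R(z_{t_1},z_{t_2},\dots)$, with weight larger than $\gamma$ times the original total weight. These constraints all hold exactly when $(z_0,z_1)=(0,1)$, or when $(z_0,z_1)=(1,0)$ and $\Gamma$ is closed under complementation.

Some $R\in\Gamma$ omits the all-$0$ tuple, and a minimal tuple of $R$ has a sensitive $1$. Put $v$ in this coordinate and the appropriate $z_0,z_1$ in the others. When $(z_0,z_1)=(0,1)$, this constraint says $v=1$. The constraint $v=0$ is obtained symmetrically. The resulting instance is $\gamma$-stable.
\end{proof}

\section{Summary and open problems}\label{sec:summary}

We have separated the Boolean CSPs into those for which logarithmic stability gives an exact algorithm and those that stay hard far beyond polylogarithmic stability. Every problem of the second kind encodes Independent Set or Nearest Codeword.

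The main question left open is the conjecture of Bilu and Linial that constant stability suffices for Max Cut. By Corollary~\ref{cor:maxcsp}, the analogous statement is false, unless $\NP=\RP$, for every NP-hard Boolean Max-CSP outside the cut-like family. For \MIS{}, our exponent $c$ is small, and we do not know whether $\Delta^{1-\eps}$-stable instances are hard for constant $\Delta$. It would also be interesting to extend the dichotomy to larger domains, where Multiway Cut and Unique Games appear.

\appendix

\section{Missing proofs}

\subsection{Proofs from Section~\ref{sec:mis}}\label{app:decoders}

We use two known tests. The first is the low-degree test in the form proved by Friedl and Sudan~\cite{FS}. There is a constant $c_1$ such that the following holds whenever $|\F|\ge c_1d$. Let $f:\F^N\to\F$, and let $P_{a,b}$ be univariate polynomials of degree at most $d$ with $\Pr_{a,b,\xi}[P_{a,b}(\xi)\ne f(a+\xi b)]=\mu\le1/10$. Then $f$ is within distance $2\mu$ of a polynomial of total degree at most $d$.

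The second is the linearity test~\cite{BCHKS}. If $f:\F_2^N\to\F_2$ is at distance at least $\rho$ from every linear function, then $\Pr_{a,b}[f(a)+f(b)\ne f(a+b)]\ge\rho$.

\begin{proof}[Proof of Lemma~\ref{lem:decoders}, Part 1]
\emph{The tables.} Write a 3CNF formula with $O(SL)$ variables that computes $C(y)$ and the bits of $My$ gate by gate, and that requires $C(y)=1$. Its satisfying assignments correspond bijectively to the accepted inputs $y$. Let $\F$ be a field of characteristic $2$ and size $q$, and fix $H\subseteq\F$ of size $h$. Index the variables by $H^m$, and force the unused ones to be $0$. A clause is a triple of indices with a triple $\beta\in\{0,1\}^3$, and it says that some $i$-th variable equals $\beta_i$. For each index $u$, add the clause $((u,u,u),(0,1,1))$.

Let $\chi_\beta$ be the polynomial on $\F^{3m}$, of individual degrees below $h$, that on $H^{3m}$ indicates the clauses with triple $\beta$. For a polynomial $T$ on $\F^{3m}$, let $\mathcal L_iT$ be its Lagrange interpolation in coordinate $i$ from the values with that coordinate in $H$. Consider the following identities between polynomials $A$ and $P^\beta_0,\dots,P^\beta_{3m}$ in $(u,v,w)\in\F^{3m}$:
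\begin{gather*}
A(u,v,w)=A(u,0,0),\qquad A=\mathcal L_iA\quad(1\le i\le m),\\
P_0^\beta=\chi_\beta\cdot(A(u,0,0)-\beta_1)(A(v,0,0)-\beta_2)(A(w,0,0)-\beta_3),\\
P_i^\beta=\mathcal L_iP_{i-1}^\beta\quad(1\le i\le3m),\qquad P_{3m}^\beta=0.
\end{gather*}
The first line says that $A$ is the low-degree extension of a function on $H^m$. The other polynomials are determined by $A$, and $P^\beta_{3m}=0$ says that $P_0^\beta$ vanishes on $H^{3m}$. So the function is Boolean and satisfies every clause. Thus there is exactly one solution for each accepted $y$, and there are no others.

List these polynomials as $T_1=A,T_2,\dots,T_J$, and fix distinct $e_1,\dots,e_J\in\F$ with Lagrange polynomials $\Lambda_j$. Put $g_y(e,z)=\sum_j\Lambda_j(e)T_j(z)$. It has total degree at most $d=J+6mh$. Let $\mathcal G$ consist of all polynomials $g$ of total degree at most $d$ on $\F^N$, where $N=3m+1$. As a table, $g$ has the bit $\mathrm{Tr}(\zeta g(p))$ at position $(p,\zeta)\in\F^N\times\F$. The encodings of two distinct field elements are at distance $1/2$.

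For $g\in\mathcal G$, read $T_j(z)$ as $g(e_j,z)$, and add the identity $g(e,z)=\sum_j\Lambda_j(e)g(e_j,z)$. All the identities have degree at most $4d$, and they hold exactly when $g$ is some $g_y$. For any other $g\in\mathcal G$, they all hold at a uniform point with probability at most $4d/q$.

\emph{The tests.} A test picks a uniform point of $\F^N$. Checking the identities there takes $O(mh)$ values of $g$, and the $s$ output bits are $s$ further values. Let $b_1,\dots,b_t$ be all these points, so that $t=O(mh+s)$. We take $q$ to be the least power of $2$ above $c_2dt/\delta$, for a large absolute constant $c_2$.

Fix distinct $\tau_1,\dots,\tau_t\in\F$. Let $\psi$ be the curve of degree below $t$ with $\psi(\tau_j)=b_j$, and let $Z(\tau)=\prod_j(\tau-\tau_j)$. The test also picks uniform $a_1,\dots,a_4\in\F^N$ and sets
\[
\phi(\tau,\sigma,\xi)=\psi(\tau)+Z(\tau)\big(a_1+\sigma a_2+\xi(a_3+\sigma a_4)\big).
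\]
It reads the positions $(\phi(\tau,\sigma,\xi),\zeta)$ for all $\tau\notin\{\tau_1,\dots,\tau_t\}$ and all $\sigma,\xi,\zeta\in\F$. Each query is uniform.

A description is the coefficient vector of a polynomial $G(\tau,\sigma,\xi)$ of total degree at most $d(t+2)$ and of degree at most $d$ in $\xi$. Its word consists of the bits $\mathrm{Tr}(\zeta G(\tau,\sigma,\xi))$. It is accepted if the values $G(\tau_j,0,0)$, used in place of $g(b_j)$, satisfy the identities at the chosen point and give $s$ output values in $\{0,1\}$. These values are the output. Taking $G=g_y\circ\phi$ proves (D1), and the stated sizes are immediate. Two distinct descriptions agree on at most a fraction $d(t+2)/(q-t)\le1/2$ of the points read. Their words are therefore at distance at least $1/4$.

\emph{Sampling.} For fixed $\psi$ and $\tau$, the $q$ lines $\xi\mapsto\phi(\tau,\sigma,\xi)$ have uniform base points and directions, and they are pairwise independent. Let $f$ be a $[0,1]$-valued function of lines with mean $\mu$. Its average over $\sigma$ has variance at most $\mu/q$, and averaging over $\tau$ preserves this bound. So its average $\bar f$ over the lines of the test satisfies
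\begin{equation}\label{eq:cheb}
\Pr\big[|\bar f-\mu|\ge\theta\big]\le\frac{\mu}{q\theta^2}.
\end{equation}

\emph{Property (D2).} Let $\eps=1/300$, and let $f$ be the fraction of bits on a line at which $\Pi$ and $g$ differ. Its mean is $\rho$. If an accepted word other than $g_\omega$ is within $\eps$ of $\Pi_\omega$, then $\bar f\ge1/4-\eps\ge\rho+1/8$. By \eqref{eq:cheb}, this has probability at most $64\rho/q\le\delta\rho$.

\emph{Property (D3).} Now let $f$ be the distance from the bits of $\Pi$ on a line to the nearest encoded univariate polynomial of degree at most $d$. If some accepted word is within $\eps$ of $\Pi_\omega$, then $\bar f\le\eps$. If $\mu>2\eps$, this has probability at most $2/(q\eps)\le\delta$.

Suppose instead that $\mu\le2\eps$. Decode the bits at each point to a nearest field element, obtaining $\tilde g:\F^N\to\F$. The table of $\tilde g$ is within $\mu$ of $\Pi$. At a point of a line, $\tilde g$ can differ from the nearest polynomial for that line only if at least a quarter of the bits at that point do. So $\tilde g$ fails the low-degree test with probability at most $4\mu$, and it is within $8\mu$ of some $g\in\mathcal G$. Then $\dist(\Pi,g)\le9\mu\le1/16$, so $g$ is not any $g_y$. Hence $g_\omega$ is accepted with probability at most $4d/q$. By the bound proved for (D2), another accepted word is within $\eps$ of $\Pi_\omega$ with probability at most $4/q$. The sum is at most $\delta$.
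\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decoders}, Part 2]
Let $z\in\F_2^S$ list the inputs and gate values of $C$ on $y$. Correct and accepting evaluation is a system of $O(S)$ affine equations in $(z,z\otimes z)$. Let $\mathcal G$ consist of the linear functions on $\F_2^{S+S^2}$, and let $g_y$ be the inner product with $(z,z\otimes z)$.

One \emph{round} checks $g(u,0)g(v,0)=g(0,u\otimes v)$ for uniform $u,v$, and checks a uniform linear combination of the equations. It uses four values of $g$. It rejects each $g\in\mathcal G$ that is not some $g_y$ with probability at least $1/4$. Let $\kappa$ be an even integer equal to a large constant times $\lceil\log(1/\delta)\rceil$. A test picks $\kappa$ independent rounds. Each bit of $My$ is a value of $g_y$, so the rounds and the outputs use points $b_1,\dots,b_t$, where $t=4\kappa+s$.

The test also picks uniform $a_1,\dots,a_\kappa$. It reads $\sum_i\alpha_ia_i+\sum_j\beta_jb_j$ for all nonzero $\alpha\in\F_2^\kappa$ and all $\beta\in\F_2^t$. A description is a linear function $G(\alpha,\beta)$, and its word lists its values on these pairs. We use the coefficient of $\beta_j$ in place of $g(b_j)$, both to check the rounds and to form the output. Each query is uniform, and (D1) and the stated sizes are immediate.

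The words of distinct descriptions are at distance at least $1/2$. The points $\sum_i\alpha_ia_i$, for $\alpha\ne0$, are uniform and pairwise independent. If $\dist(\Pi,g)=\rho\le1/16$, Chebyshev's inequality therefore gives
\[
\Pr\big[\dist(\Pi_\omega,g_\omega)\ge1/2\big]\le\frac{16\rho}{2^\kappa-1}.
\]
This proves (D2).

For (D3), first suppose that $\Pi$ is at distance more than $1/16$ from all of $\mathcal G$. Acceptance requires $\Pi(a_{2i-1})+\Pi(a_{2i})=\Pi(a_{2i-1}+a_{2i})$ for all $i\le\kappa/2$, which has probability at most $(15/16)^{\kappa/2}$. Otherwise $\Pi$ is within $1/16$ of some $g\in\mathcal G$ that is not any $g_y$. It is then accepted with probability at most $(3/4)^\kappa+1/(2^\kappa-1)$. Both bounds are at most $\delta$.
\end{proof}

\subsection{Proofs from Section~\ref{sec:csp}}\label{app:ncp}

The encoding by power sums and the reconstruction of algebraic roots below follow the method of~\cite{OAI}; see also~\cite{KL}. We will use the following consequence of the Vandermonde determinant. In characteristic $2$, if two finite sets have the same power sums of orders $0,\dots,T$, then their symmetric difference is empty or has at least $T+2$ elements.

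\begin{proof}[Proof of Theorem~\ref{thm:ncp}]
\emph{The instance.} Let the formula have $n\ge2$ variables, all of which occur, and $m$ clauses. Let $\sigma^*$ be its satisfying assignment. Put $K=2(\gamma+1)m$ and $T=4nK^3$. Let $\F$ be the smallest field of characteristic $2$ with more than $n+12nK^3T$ elements. Fix distinct $a_1,\dots,a_n\in\F$, and let $P$ be the set of all other elements.

A \emph{type} is a pair $\theta=(C,\beta)$, where $C$ is a clause and $\beta$ is an assignment to its variables that satisfies it. For each type and each $p\in P$, we use $|\F|$ Boolean variables to describe a set $S_p^\theta\subseteq\F$. We impose two conditions, both of which are systems of linear equations over $\F_2$.
\begin{enumerate}
\item[(E1)] For each $p$, the symmetric difference over $\beta$ of the sets $S_p^{C,\beta}$ has odd size and does not depend on $C$.
\item[(E2)] For each $\theta=(C,\beta)$, each variable $i$ of $C$ and each $0\le j\le T$, the function
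\[
p\ \mapsto\sum_{w\in S_p^\theta}\Big(\frac{w-\beta_i}{p-a_i}\Big)^j
\]
agrees on $P$ with a polynomial $\nu_j\in\F[X]$ of degree at most $(n-2)j$.
\end{enumerate}
Let $Q$ be the polynomial of degree below $n$ with $Q(a_i)=\sigma_i^*$. The solution $x^*$ has $S_p^{C,\beta}=\{Q(p)\}$ if $\beta$ agrees with $\sigma^*$, and $S_p^{C,\beta}=\emptyset$ otherwise. It is feasible and has $m|P|$ ones, and $\sigma^*$ can be read from it by interpolation.

Let $x\ne x^*$ be feasible. If it has more than $(\gamma+1)m|P|=K|P|/2$ ones, then $\loss(x^*,x)>\gamma m|P|\ge\gamma\cdot\gain(x^*,x)$. So assume that it has at most $K|P|/2$ ones. We show that each of its sets has the same power sums, up to order $T$, as the corresponding set of $x^*$.

\emph{Reconstructing roots.} Fix a type $\theta$. By (E2) and the binomial theorem, the power sum $\sum_{w\in S_p^\theta}w^j$ is a polynomial $\mu_j(p)$ of degree at most $nj$, for $j\le T$. At least half of the sets $S_p^\theta$ have size at most $K$. So some size $k\le K$ occurs on a set $P'\subseteq P$ with $|P'|\ge|P|/(4K)>3nK^2T$. We claim that there is a set $\mathcal R^\theta$ of $k$ elements of the algebraic closure of $\F(X)$, each of degree at most $K$ over $\F(X)$, with
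\begin{equation}\label{eq:roots}
\mu_j=\sum_{\alpha\in\mathcal R^\theta}\alpha^j\qquad(0\le j\le T).
\end{equation}

If $k=0$, every $\mu_j$ vanishes on $P'$ and is zero. Otherwise let $\Delta=\det(\mu_{a+b})_{0\le a,b<k}$. At each $p\in P'$ it is the square of a nonzero Vandermonde determinant. So the system $\sum_{b<k}g_b\mu_{a+b}=-\mu_{a+k}$, for $0\le a<k$, has a unique solution over $\F(X)$. By Cramer's rule, $\Delta$ and all $\Delta g_b$ are polynomials of degree at most $2nK^2$.

At $p\in P'$, the polynomial $Y^k+\sum_bg_bY^b$ specializes to $\prod_{w\in S_p^\theta}(Y-w)$. Its discriminant is thus nonzero, and we let $\mathcal R^\theta$ be its set of roots. Their $j$-th power sum $s_j$ is an integer polynomial of degree at most $j$ in the $g_b$. Hence $\Delta^j(s_j-\mu_j)$ is a polynomial of degree at most $3nK^2T$ that vanishes on $P'$. This proves \eqref{eq:roots}.

\emph{The roots have no finite poles.} Let $\theta=(C,\beta)$, let $i$ be a variable of $C$, and put $\alpha_i=(\alpha-\beta_i)/(X-a_i)$ for $\alpha\in\mathcal R^\theta$. By \eqref{eq:roots} and the binomial theorem, the power sums of these elements are the polynomials $\nu_j$. Consider a valuation $v$ on the algebraic closure. Call it \emph{finite} if it extends the order of vanishing at an irreducible polynomial, and \emph{infinite} if it extends $-\deg$. We claim that
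\begin{equation}\label{eq:val}
v(\alpha_i)\ge0\ \text{ for finite }v,\qquad v(\alpha_i)\ge-(n-2)\ \text{ for infinite }v.
\end{equation}

Put $\eta=\alpha_i$ in the first case and $\eta=\alpha_i/X^{n-2}$ in the second. The power sums of these $k$ distinct elements have nonnegative valuation up to order $T$. Let $N_j=(\sum_\eta\eta^{j+a+b})_{0\le a,b<k}$. Then $N_j=V\,\mathrm{diag}(\eta^j)\,V^{\top}$ for an invertible Vandermonde matrix $V$, so $N_jN_0^{-1}$ has the eigenvalues $\eta^j$.

The determinant of $(\nu_{a+b})$ is a nonzero polynomial of degree at most $(n-2)k(k-1)$. It equals $\det N_0$ in the first case and $X^{(n-2)k(k-1)}\det N_0$ in the second. In both cases $v(\det N_0)\le nK^2$. For $j=2nK^3\le T-2K$, the entries of $N_jN_0^{-1}$ therefore have valuation at least $-nK^2$, and so do its eigenvalues. Thus $v(\eta)\ge-1/(2K)$. Since $\eta$ has degree at most $K$ over $\F(X)$, a negative $v(\eta)$ would be at most $-1/K$. This proves \eqref{eq:val}.

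\emph{The only root is $Q$.} By \eqref{eq:val}, $v(\alpha-\beta_i)\ge1$ for every valuation $v$ above $X-a_i$. This cannot hold for both values of $\beta_i$. So, for a fixed $C$, the sets $\mathcal R^{C,\beta}$ are disjoint. Their union has at most $7K$ elements. By (E1), its power sums do not depend on $C$, and the one of order $0$ equals $1$. Since $14K<T+2$, the union is one nonempty set $\mathcal R$, the same for all clauses.

Each $\alpha\in\mathcal R$ thus selects a satisfying $\beta$ for every clause, and these agree on shared variables. By uniqueness they all agree with $\sigma^*$. Consider
\[
\xi=\frac{\alpha-Q}{\prod_{i=1}^n(X-a_i)}.
\]
By \eqref{eq:val}, $\alpha-Q$ has valuation at least $1$ above each $X-a_i$, at least $0$ for every other finite $v$, and at least $-(n-1)$ for every infinite $v$. So $v(\xi)\ge0$ for all finite $v$, and $v(\xi)\ge1$ for all infinite $v$. The same then holds for the conjugates of $\xi$. The constant term of its minimal polynomial is therefore a polynomial in $X$ that vanishes at infinity, which means that it is zero. Hence $\xi=0$ and $\mathcal R=\{Q\}$.

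By \eqref{eq:roots}, every set of $x$ now has the same power sums, up to order $T$, as the corresponding set of $x^*$. Where the two sets differ, $x$ removes at most one element and adds at least $T+1>\gamma$ elements. Summing over the sets gives $\loss(x^*,x)>\gamma\cdot\gain(x^*,x)$.
\end{proof}

\end{document}
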